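# Near-Optimal Matched Pairs in Optimal Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask how well $n$ points in a Euclidean space of fixed dimension can be paired in $O(n\log n)$ time, the least time in which any approximation ratio is attainable. The best known deterministic ratio was $O(n^{0.206})$ in the plane and $O(n^{0.412})$ in higher dimensions. We give a deterministic algorithm with ratio $1+\varepsilon$ for every fixed $\varepsilon>0$ in every fixed dimension, which settles a question of Hougardy and Tammemaa. As in the spanning tree designs of Arbour, Dimmery and Rao, the algorithm replaces the complete graph by tree-like graphs on which the problem is easy. As a consequence, treatment assignments with nearly optimal Wasserstein balance can be computed in $O(n\log n)$ time.

## 1 Introduction

An experimenter comparing two treatments often starts by arranging the subjects into similar pairs. A coin flip within each pair then decides who is treated. The standard way to choose the pairs is to minimize the total distance between partners (Greevy et al., 2004). This is the *Euclidean minimum weight perfect matching* problem. It can be solved in polynomial time, but known exact algorithms are far from linear.

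Arbour, Dimmery and Rao (2020) obtain a fast design by another route. They discard all of the similarity graph except a spanning tree, and solve their assignment problem exactly on that tree with one alternating walk. They do not consider approximating the optimal matching. We take up that problem.

Any deterministic matching algorithm whose approximation ratio depends only on $n$ needs $\Omega(n\log n)$ time in the algebraic decision tree model (Grigoriadis and Kalantari, 1986). Hougardy and Tammemaa (2024) ask which ratio a deterministic algorithm can reach in $O(n\log n)$ time. Our answer improves on earlier work in two respects.

*Accuracy in optimal time.* Every ratio $1+\varepsilon$ is attainable. Even with randomization, the best ratio previously known at this running time exceeded $10^5$.

*Determinism.* The algorithm uses no randomness, whereas the approximation schemes of Arora (1998) and Varadarajan and Agarwal (1999) are randomized.

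Our contributions are:

- A procedure that grows a forest in $O(n\log n)$ time and yields a constant-factor matching.
- A reduction, in the same time, to groups of points whose spanning trees have total length comparable to the optimal matching.
- A deterministic $O(n\log n)$ approximation scheme, obtained by making each group tree-like and solving the result exactly.

Section 2 states the problem and Section 3 reviews existing algorithms. Section 4 constructs the forests. Section 5 gives the approximation scheme and its consequence for covariate balance. Section 6 works through two examples. The remaining proofs are in the appendix.

## 2 Background and Problem Description

We are given a set $P$ of $n$ points in $\mathbb R^D$, called *units*, with $n$ even. The total Euclidean length of a set of edges $E$ is $\ell(E)$. Two quantities appear throughout:

- $\mathrm{OPT}(P)$, or simply $\mathrm{OPT}$, is the least length of a perfect matching of $P$. We fix an optimal matching $M^*$.
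- $\mathrm{MST}(P)$ is the least length of a spanning tree of $P$.

An edge *leaves* a set if exactly one of its endpoints lies in the set. A family of sets is *laminar* if any two members are nested or disjoint. We make the following assumptions.

**Assumption 1.** The dimension $D$ and the accuracy $\varepsilon\in(0,1/8]$ are fixed. Constants in $O(\cdot)$ may depend on both.

**Assumption 2.** Computation takes place on a real RAM. Real arithmetic, square roots and comparisons take constant time, as do arithmetic and array indexing with $O(\log n)$-bit integers.

We do not need a floor function on the reals. We round only $O(n)$ numbers, each of size $n^{O(1)}$, and binary search does this in $O(n\log n)$ time.

By the triangle inequality, two coincident units can be paired with each other at no loss. After sorting and removing such pairs, we may take the units to be distinct.

A *$t$-spanner* is a graph on a point set in which every two points $x,x'$ are joined by a path of length at most $t\|x-x'\|$. The following is the only non-elementary result on which our main theorem relies.

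**Proposition 1** (Gudmundsson, Levcopoulos and Narasimhan, 2002; see also Narasimhan and Smid, 2007). *Fix $D$ and $t>1$. For a set $P'$ of $p$ points in $\mathbb R^D$, one can deterministically compute in $O(p\log p)$ time a $t$-spanner with $O(p)$ edges and length at most $C\cdot\mathrm{MST}(P')$, where $C$ depends only on $D$ and $t$.*

## 3 Speed in existing matching algorithms

Earlier algorithms are of three kinds. Bounds are for the plane unless stated otherwise.

- **Deterministic and accurate.** Varadarajan (1998) finds an optimal matching in $O(n^{3/2}\log^5 n)$ time. Vaidya (1989) finds a $(1+\varepsilon)$-approximation in $n^{3/2}\log^{O(1)}n$ time.
- **Randomized and near-linear.** Arora (1998) obtains ratio $1+\varepsilon$ in $n\log^{O(1/\varepsilon)}n$ time. Varadarajan and Agarwal (1999) reduce the time to $O(\varepsilon^{-3}n\log^6 n)$.
- **Time $O(n\log n)$.** Rao and Smith (1998) obtain ratio $n/2$ deterministically and about $122{,}906$ with randomization. Hougardy and Tammemaa (2024) improve the deterministic ratio to $O(n^{0.206})$, and to $O(n^{0.412})$ in every fixed dimension.

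The closest method to ours is the $O(n\log n)$ approximation scheme of Rao and Smith for the traveling salesman problem. Its error is a small fraction of $\mathrm{MST}(P)$. That suffices for tours, which are at least as long as a minimum spanning tree. A matching can be arbitrarily shorter.

To close this gap we use the moat growing method of Agrawal, Klein and Ravi (1995) and Goemans and Williamson (1995). We also use its prize-collecting variant, which Bateni, Hajiaghayi and Marx (2011) developed to decompose Steiner forest instances (see also Eisenstat, Klein and Mathieu, 2012). The fast implementation of moat growing by Cole et al. (2001) takes $O(n\log^2 n)$ time on sparse graphs, which is too slow here.

We save a logarithm by allowing clusters to stop only at geometrically spaced times, an idea from the distributed algorithms of Lenzen and Patt-Shamir (2014) and Coupette, Montaseri and Lenzen (2024). We combine it with a bucket queue (Dial, 1969) whose resolution becomes coarser as time passes.

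## 4 Matching on Forests

### 4.1 Walking a forest

An *even network* for $P$ is a graph whose vertices are located in $\mathbb R^D$ and include the units, and in which each component contains an even number of units. Such a network can be turned into a matching by walking a spanning forest and alternating. This step is classical and also appears in Rao and Smith (1998).

**Proposition 2.** *Given an even network $H$ for $P$, a perfect matching of $P$ of length at most $\ell(H)$ can be found in time linear in the size of $H$. In particular, $\mathrm{OPT}(P)\le\mathrm{MST}(P)$.*

A single spanning tree already fixes the scale of the problem. Let $G$ be a 2-spanner of $P$ with $O(n)$ edges, and compute a minimum spanning tree of $G$. Call a tree edge *odd* if its removal leaves two parts of odd size. Let $\Delta>0$ be the length of the longest odd edge.

Deleting all other tree edges leaves an even network, so $\mathrm{OPT}\le n\Delta$. Conversely, some pair of $M^*$ crosses the cut defined by the longest odd edge. The spanner path of that pair also crosses the cut, and every edge of $G$ across the cut has length at least $\Delta$. Hence $\Delta\le 2\,\mathrm{OPT}$.

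Put $N=\lceil n/\varepsilon\rceil$ and rescale so that $\Delta=2Nn$. Then

$$Nn\le \mathrm{OPT}\le 2Nn^2. \tag{1}$$

Delete from $G$ all edges longer than $4Nn^2$, and give each remaining edge the cost $c(e)=\lceil\ell(e)\rceil$.

For the analysis, take a shortest spanner path for each pair of $M^*$, and let $L$ be a spanning forest of the union of these paths. Then $\ell(L)\le2\,\mathrm{OPT}$, so no edge of $L$ was deleted. The forest $L$ has fewer than $n$ edges, connects the two units of every pair of $M^*$, and satisfies

$$c(L)+2n\le 2\,\mathrm{OPT}+3n\le 3\,\mathrm{OPT}. \tag{2}$$

### 4.2 Growing a forest

Algorithm 1 builds a forest $F$, whose components we call *clusters*. Each cluster $S$ accumulates a weight $y_S$, initially zero. The *load* of an edge $e$ is the sum of $y_S$ over all past and present clusters that $e$ leaves.

Growth is driven by the *needy* clusters, which are defined by one of two rules.

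- **Parity rule.** A cluster is needy if it has an odd number of vertices.
- **Budget rule.** Each vertex starts with a positive integer budget. The *balance* of a cluster is the total unspent budget of its vertices. A cluster is needy if its balance is positive.

> **Algorithm 1: Forest growth**
>
> **Input:** a multigraph with at most $n$ vertices and $m$ edges, positive integer costs $c$, and a rule.
> **Output:** a forest $Z$.
>
> 1. Start with $F=\emptyset$ and singleton clusters.
> 2. For $k=0,1,2,\dots$, declare the needy clusters *awake* and all others *asleep*. If none is awake, go to step 3. Otherwise run *epoch* $k$, which consists of $N$ rounds of the following form.
>    - Each awake cluster $S$ increases $y_S$ by $2^k$. Under the budget rule it also pays $2^k$, or its whole balance if that is smaller.
>    - While some edge $e$ between different clusters has load at least $c(e)$, add $e$ to $F$. The merged cluster is awake.
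> 3. Examine the edges of $F$ from last to first. Delete $e$ if it merged a cluster $B$ that was then asleep and no surviving later edge has an endpoint in $B$. Return the surviving edges.

A needy cluster is always awake. A cluster that falls asleep stays asleep until it is merged.

**Proposition 3.** *Let $s_k$ be the number of needy clusters at the start of epoch $k$. At the end of any epoch $\kappa$, put $Y=N\sum_{k=1}^{\kappa}2^{k-1}s_k$.*

*(a) For every set $L$ of at most $n$ edges,*

$$\sum_{S:\ \text{some edge of }L\text{ leaves }S}y_S\ \le\ c(L)+2n+4\varepsilon Y.$$

*If $\kappa$ is the last epoch, then the following also hold.*

*(b) $c(Z)\le 4Y+2Nn$.*

*(c) There is a laminar family $\mathcal B$ of clusters, each asleep at some time, that covers all vertices. No edge of $Z$ leaves a member of $\mathcal B$. For any two components of $Z$, some member contains exactly one of them.*

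*(d) The algorithm takes $O((m+N)(\kappa+1)+n\log n)$ operations.*

Part (d) is where the time is saved. No vertex falls asleep during an epoch, so each edge has to be rescheduled at most twice per epoch. Parts (a) and (b) show that the delay in falling asleep and the coarse rounds cost only a constant factor.

### 4.3 A Constant-Factor Matching

We first run Algorithm 1 on $G$ with the parity rule, and walk the resulting forest.

**Proposition 4.** *This computes, in $O(n\log n)$ time, a perfect matching $M_0$ with $\ell(M_0)\le 26\,\mathrm{OPT}$.*

### 4.4 On Independent Groups

Next we contract each pair $v\in M_0$ to a single vertex of $G$, drop loops, and give $v$ the budget $\phi_v=\lceil\ell(v)/\varepsilon\rceil$. We run Algorithm 1 with the budget rule. The components of its output divide the units into *groups* $P_1,\dots,P_J$. Each group is a union of pairs, so it has even size.

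**Proposition 5.** *The groups are computed in $O(n\log n)$ time, and*

$$\sum_j\mathrm{MST}(P_j)\le\frac{112}{\varepsilon}\,\mathrm{OPT},\qquad \sum_j\mathrm{OPT}(P_j)\le(1+222\varepsilon)\,\mathrm{OPT}.$$

The second inequality says that the groups may be matched separately. The first says that we can afford an error proportional to the spanning tree of each group.

## 5 An Approximation Scheme through Contracting Trees

Within a group we begin with a short spanner and subdivide its edges. We then identify certain vertices that can be connected by very short trees. The resulting graph decomposes along a quadtree, with boundedly many vertices on the boundary of each cell. Its parity problem can therefore be solved exactly from the leaves upward. Adding the short trees back gives an even network, which we walk.

**Proposition 6.** *Fix $\eta>0$. For a set $P'$ of $p$ points in $\mathbb R^D$, with $p$ even, one can deterministically compute in $O(p\log p)$ time a perfect matching of length at most $\mathrm{OPT}(P')+\eta\,\mathrm{MST}(P')$.*

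This proposition adapts the method of Arora (1998) and Rao and Smith (1998), phrased in terms of contraction as in Klein (2008). We give a full proof but claim no novelty for its technique.

> **Algorithm 2: Near-optimal matched pairs**
>
> **Input:** $P\subset\mathbb R^D$ and $\varepsilon$.
> **Output:** a perfect matching of $P$.
>
> 1. Build $G$ and its costs as in Section 4.1.
> 2. Grow a forest with the parity rule and walk it to obtain $M_0$.
> 3. Grow a forest with the budget rule to obtain the groups.
> 4. Match each group using Proposition 6 with $\eta=\varepsilon^2$.

**Theorem 1.** *For every fixed $D$ and $\varepsilon>0$, a perfect matching of length at most $(1+\varepsilon)\,\mathrm{OPT}$ on an even number $n$ of points in $\mathbb R^D$ can be computed deterministically in $O(n\log n)$ time.*

*Proof.* By Propositions 5 and 6, the output of Algorithm 2 has length at most

$$\sum_j\mathrm{OPT}(P_j)+\varepsilon^2\sum_j\mathrm{MST}(P_j)\le(1+334\varepsilon)\,\mathrm{OPT}.$$

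Steps 1 to 3 take $O(n\log n)$ time. So does step 4, because the groups are disjoint. Running the algorithm with $\varepsilon/334$ in place of $\varepsilon$ gives the claim. ∎

### 5.1 Probabilistic Interpretation

The quadtree in Proposition 6 can be viewed as a draw from Arora's distribution of randomly shifted quadtrees. A tree edge of length about $2^i$ times a small constant is needed only when a particular hyperplane bounds cells of side $2^i$. That happens with probability $2^{-i}$, so the expected length of the trees is small.

Our bound on this length is a sum of $D$ terms, each depending on one coordinate of the shift. We can therefore find the best shift one coordinate at a time, and no sampling is needed.

### 5.2 Balance and Two Sample Tests

Arbour, Dimmery and Rao read a design as the optimizer of a two-sample statistic. Theorem 1 has a reading of this kind. For an assignment $\mathbf u\in\{-1,1\}^n$ with equal arms, let $\mathcal W(\mathbf u)$ be the least length of a matching of treated units to controls. This is $n/2$ times the 1-Wasserstein distance between the arms. Minimizing it gives the pure strategy optimal design for Lipschitz outcomes (Kallus, 2018).

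Every such assignment has $\mathcal W(\mathbf u)\ge\mathrm{OPT}$. An assignment that splits each pair of a matching $M$ has $\mathcal W(\mathbf u)\le\ell(M)$. Now flip a coin within each pair from Theorem 1. All $2^{n/2}$ resulting assignments minimize $\mathcal W$ to within a factor $1+\varepsilon$.

## 6 Examples

We report no simulations. Two small instances show why the grouping step is needed.

**Twins.** Replace each of $n/2$ sites of the unit grid by two units at distance $\delta<1/4$, centered on the site. Then $\mathrm{OPT}=n\delta/2$, while $\mathrm{MST}(P)\ge(n/2-1)(1-\delta)$. As $\delta\to0$, Proposition 6 applied to all of $P$ guarantees no bounded ratio. For small enough $\delta$, the first inequality of Proposition 5 forces each group to be a single pair of twins.

**Ring.** Place $n\ge4$ units on a circle, with consecutive distances alternating between $1$ and $3/2$. The short gaps form an optimal matching, and the long gaps form a $3/2$-approximation. If the pairs of the second matching were used as groups, no work inside the groups could improve it. So the components of a constant-factor solution cannot in general serve as groups. The budgets let such components merge first.

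## 7 Conclusion

Euclidean minimum weight perfect matching admits a deterministic $(1+\varepsilon)$-approximation in $O(n\log n)$ time in every fixed dimension. A spanning tree fixes the scale, one forest gives a constant-factor matching, and a second forest isolates groups that can be made tree-like at little cost.

The dependence on $n$ matches the known lower bound. The hidden constant is exponential in a power of $1/\varepsilon$, so the result is a theoretical one. We have not tried to optimize that dependence.

## References

- A. Agrawal, P. Klein and R. Ravi (1995). When trees collide: an approximation algorithm for the generalized Steiner problem on networks. *SIAM J. Comput.* 24.
- D. Arbour, D. Dimmery and A. Rao (2020). Efficient balanced treatment assignments for experimentation. arXiv:2010.11332.
- S. Arora (1998). Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. *J. ACM* 45.
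- M. Bateni, M. Hajiaghayi and D. Marx (2011). Approximation schemes for Steiner forest on planar graphs and graphs of bounded treewidth. *J. ACM* 58.
- R. Cole, R. Hariharan, M. Lewenstein and E. Porat (2001). A faster implementation of the Goemans–Williamson clustering algorithm. *SODA*.
- C. Coupette, A. Montaseri and C. Lenzen (2024). Model-agnostic approximation of constrained forest problems. arXiv:2407.14536.
- R. Dial (1969). Algorithm 360: shortest-path forest with topological ordering. *Commun. ACM* 12.
- D. Eisenstat, P. Klein and C. Mathieu (2012). An efficient polynomial-time approximation scheme for Steiner forest in planar graphs. *SODA*.
- M. Goemans and D. Williamson (1995). A general approximation technique for constrained forest problems. *SIAM J. Comput.* 24.
- R. Greevy, B. Lu, J. Silber and P. Rosenbaum (2004). Optimal multivariate matching before randomization. *Biostatistics* 5.
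- M. Grigoriadis and B. Kalantari (1986). A lower bound to the complexity of Euclidean and rectilinear matching algorithms. *Inform. Process. Lett.* 22.
- J. Gudmundsson, C. Levcopoulos and G. Narasimhan (2002). Fast greedy algorithms for constructing sparse geometric spanners. *SIAM J. Comput.* 31.
- S. Hougardy and K. Tammemaa (2024). Fast approximation algorithms for Euclidean minimum weight perfect matching. arXiv:2407.07749.
- N. Kallus (2018). Optimal a priori balance in the design of controlled experiments. *J. R. Stat. Soc. B* 80.
- P. Klein (2008). A linear-time approximation scheme for TSP in undirected planar graphs with edge-weights. *SIAM J. Comput.* 37.
- C. Lenzen and B. Patt-Shamir (2014). Improved distributed Steiner forest construction. arXiv:1405.2011.
- G. Narasimhan and M. Smid (2007). *Geometric Spanner Networks.* Cambridge University Press.
- S. Rao and W. Smith (1998). Approximating geometrical graphs via "spanners" and "banyans". *STOC*.
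- P. Vaidya (1989). Approximate minimum weight matching on points in $k$-dimensional space. *Algorithmica* 4.
- K. Varadarajan (1998). A divide-and-conquer algorithm for min-cost perfect matching in the plane. *FOCS*.
- K. Varadarajan and P. Agarwal (1999). Approximation algorithms for bipartite and non-bipartite matching in the plane. *SODA*.

## A Proofs

### Proof of Proposition 2

Take a spanning tree $T$ of a component that contains units. List its units $x_1,\dots,x_{2r}$ in the order in which a depth-first walk first visits them. The walk uses each edge twice, so by the triangle inequality the cycle $x_1x_2\cdots x_{2r}x_1$ has length at most $2\ell(T)$. Alternate edges of this cycle form two perfect matchings of these units. Keep the shorter one, and repeat for each component. ∎

### Proof of Proposition 3

At the start of each round, every edge between different clusters has load below its cost. An edge added in that round must have gained load, so it has an awake endpoint. Thus *every merge involves at least one awake cluster*. In particular, at most $s_k$ clusters are awake at any time during epoch $k$.

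**(a)** A round increases the load of an edge by at most $2^{\kappa+1}$. The load stops changing once both endpoints are in one cluster. Hence every load is at most $c(e)+2^{\kappa+1}$.

The sum in (a) is at most the total load of $L$, and so at most $c(L)+2^{\kappa+1}n$. If $\kappa\ge1$, then $Y\ge N2^{\kappa-1}$, because $s_\kappa\ge1$. In all cases, therefore, $2^\kappa\le1+2Y/N$. Since $n/N\le\varepsilon$, the bound follows.

**(b)** Let $\deg(S)$ be the number of edges of $Z$ that leave $S$. We claim that a sleeping cluster $B$ never has $\deg(B)=1$.

If $B$ is never merged, then $\deg(B)=0$. Otherwise let $e$ be the edge that merges it, which is the earliest edge of $F$ leaving $B$. The other cluster merged by $e$ was awake. So $e$ survives step 3 exactly when some later surviving edge leaves $B$. This proves the claim.

Fix a round and contract the clusters present at its start. These clusters are subtrees of the final forest $F$, so the edges of $Z$ between them form a forest. Its non-isolated nodes have average degree at most 2, and the sleeping ones among them have degree at least 2. In epoch $k$, the degrees of the awake clusters therefore sum to at most $2s_k$.

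Every edge of $Z$ has load at least its cost. Summing over rounds gives

$$c(Z)\le\sum_S y_S\deg(S)\le 2N\sum_{k=0}^{\kappa}2^ks_k\le 2Nn+4Y.$$

**(c)** Let $\mathcal B$ consist of the final clusters, together with the sleeping cluster of each deleted edge. This family is laminar and covers all vertices, and each member was asleep at some time. By step 3, no edge of $Z$ leaves a member.

Let $u$ and $v$ lie in different components of $Z$. If they lie in different final clusters, one of those separates them. Otherwise their path in $F$ contains a deleted edge. Among the deleted edges on this path, let $e$ be the one added last, and let $B$ be its sleeping cluster.

Any other edge of $F$ leaving $B$ was added after $e$ and was also deleted. By the choice of $e$, no such edge lies on the path. So exactly one edge of the path leaves $B$, and $B$ contains exactly one of $u$ and $v$.

**(d)** Let $A(v)$ be the sum of $y_S$ over past and present clusters containing $v$. While $u$ and $v$ are in different clusters, the load of $uv$ is $A(u)+A(v)$. During epoch $k$, the value $A(v)$ is constant until $v$ is awake and then grows by $2^k$ per round. It can be evaluated in constant time from its value at the start of the epoch and the round in which $v$ woke.

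Keep one bucket for each of the $N$ rounds. At the start of the epoch, compute for each edge between different clusters the round in which its load would reach its cost at the current rates. If that round lies within the epoch, put the edge in its bucket. When a vertex wakes, repeat this for its incident edges.

Each vertex wakes at most once per epoch, so each edge is inserted at most three times. Rates only increase within an epoch, so no entry is too early, and the most recent entry is exact. Each round scans its bucket and adds every edge whose endpoints are still in different clusters. This takes $O(m+N)$ operations per epoch.

Store a vertex list for each cluster and a cluster label for each vertex. Relabeling the smaller cluster at each merge takes $O(n\log n)$ operations overall. Sizes and balances need updating only at merges and between epochs, since growth by $t$ turns a balance $\beta$ into $\max(0,\beta-t)$.

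For step 3, record the merges in a binary forest whose nodes are the clusters. When an edge survives, mark its endpoints and their ancestors, stopping at nodes that are already marked. The test for $B$ is then whether $B$ is marked. This takes $O(n)$ operations in total. ∎

### Proof of Proposition 4

Consider the end of any epoch $\kappa$, and let $1\le k\le\kappa$. Fix a round of epoch $k-1$. Each odd cluster at the start of epoch $k$ is a disjoint union of clusters from that round. At least one of those is odd, and hence awake. So at least $s_k$ odd clusters grow in every round of epoch $k-1$. It follows that

$$Y\le\sum_{|S|\text{ odd}}y_S.$$

Every odd set separates some pair of $M^*$, so some edge of $L$ leaves it. Proposition 3(a) and (2) give $Y\le3\,\mathrm{OPT}+4\varepsilon Y$. As $\varepsilon\le1/8$, we get $Y\le6\,\mathrm{OPT}$.

For $\kappa\ge1$ we have $N2^{\kappa-1}\le Y$. By (1), the algorithm therefore stops after $O(\log n)$ epochs, and all its integers are of size $n^{O(1)}$. Proposition 3(d) gives the running time. Proposition 3(b) and (1) give

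$$\ell(Z)\le c(Z)\le 24\,\mathrm{OPT}+2Nn\le26\,\mathrm{OPT}.$$

Finally, let $K$ be a component of $Z$, and let $B$ be the smallest member of $\mathcal B$ containing it. By Proposition 3(c), $K$ is obtained from $B$ by removing the maximal members of $\mathcal B$ properly inside $B$. These members are disjoint. Every member of $\mathcal B$ has even size, since it was once asleep. Thus $|K|$ is even, and Proposition 2 applies to $Z$. ∎

### Proof of Proposition 5

**Length and time.** Consider a cluster with positive balance at the start of epoch $k\ge1$. In each round of epoch $k-1$, some cluster inside it still had positive balance after paying, and so paid the full $2^{k-1}$. Hence, at the end of any epoch,

$$Y\le\sum_v\phi_v\le\frac{26\,\mathrm{OPT}}{\varepsilon}+n\le\frac{27\,\mathrm{OPT}}{\varepsilon}.$$

As before, there are $O(\log n)$ epochs and the time is $O(n\log n)$. The edges of $M_0\cup Z$ connect each group. By Proposition 3(b),

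$$\sum_j\mathrm{MST}(P_j)\le\Big(26+\frac{108}{\varepsilon}+2\Big)\mathrm{OPT}\le\frac{112}{\varepsilon}\,\mathrm{OPT}.$$

**Bad pairs.** The multigraph $M_0\cup M^*$ is a disjoint union of alternating cycles, where a common edge counts as a cycle of length two. Call a pair $v\in M_0$ *bad* if some $B\in\mathcal B$ contains $v$ but misses another $M_0$-pair on the same cycle. Call it *good* otherwise. By Proposition 3(c), all good pairs on a cycle lie in one group.

Attribute each payment of a cluster, in any way, to the unspent budgets of its members. Let $v$ be bad, with witness $B$. Since $B$ fell asleep, all of $\phi_v$ was paid by clusters $S$ with $v\in S\subseteq B$.

Each such $S$ contains $v$ and misses another pair on its cycle. In the contracted graph, $L$ connects all pairs on that cycle, so some edge of $L$ leaves $S$. A cluster $S$ pays at most $y_S$ in total. Proposition 3(a) and (2) now give

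$$\sum_{v\text{ bad}}\ell(v)\le\varepsilon\sum_{v\text{ bad}}\phi_v\le\varepsilon\,(3\,\mathrm{OPT}+4\varepsilon Y)\le111\varepsilon\,\mathrm{OPT}.$$

**A matching within the groups.** Keep every bad pair as it is. From each cycle that has a good pair, remove the good $M_0$-edges. What remains is a set of paths, made of $M^*$-edges and bad edges, whose ends are exactly the units of the good pairs. Match the two ends of each path.

This gives a perfect matching of $P$ in which every pair lies inside a group. By the triangle inequality, its length is at most

$$\ell(M^*)+2\sum_{v\text{ bad}}\ell(v)\le(1+222\varepsilon)\,\mathrm{OPT}.\qquad∎$$

### Proof of Proposition 6

In a graph with some marked vertices, a *join* is an edge set that has odd degree exactly at the marked vertices.

Let $H$ be a $(1+\eta/2)$-spanner of $P'$ from Proposition 1. It has $m=O(p)$ edges and length $W\le C\cdot\mathrm{MST}(P')$. Mark all units. Take a shortest spanner path for each pair of an optimal matching. The symmetric difference of these paths is a join of length at most

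$$(1+\eta/2)\,\mathrm{OPT}(P')\le\mathrm{OPT}(P')+\tfrac{\eta}{2}\,\mathrm{MST}(P'). \tag{3}$$

Fix a power of two $q\ge\max(1,8D^{3/2}C/\eta)$, and rescale so that $W=qm$. Since $H$ is connected, we may translate $P'$ into $[0,W]^D$. Let $R$ be the power of two with $W<R\le2W$, so that $R=O(p)$. Floors of vectors are taken coordinatewise.

**Step 1: subdividing.** Consider an edge $xx'$, an axis $a$, and an integer $t$ with

$$\min(\lfloor x_a\rfloor,\lfloor x'_a\rfloor)<t\le\max(\lfloor x_a\rfloor,\lfloor x'_a\rfloor).$$

Insert a new unmarked vertex where the edge meets the hyperplane $h=\{z:z_a=t\}$, and call it a *gate of $h$*. Gates at the same location remain distinct and are ordered arbitrarily along their edge. The number of gates is

$$g\le\sqrt D\,W+Dm\le2DW.$$

The gates cut the edges into *pieces*, which we label by integer vectors. The first piece of $xx'$ has label $\lfloor x\rfloor$. On passing a gate of axis $a$, coordinate $a$ of the label moves one step toward $\lfloor x'_a\rfloor$. The last piece then has label $\lfloor x'\rfloor$, and a piece with label $\lambda$ lies in the cube $\lambda+[0,1]^D$.

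**Step 2: building short trees.** For $0\le i\le\log_2R$, an *$i$-tile* of $h$ is a nonempty class of gates of $h$ whose locations $z$ share the value $\lfloor qz/2^i\rfloor$. The $(-1)$-tiles are the individual gates. Tiles are nested, and an $i$-tile has diameter at most $\sqrt D\,2^i/q$.

Let $\mu_{h,i}$ be the number of $(i-1)$-tiles of $h$ minus the number of its $i$-tiles. These differences telescope, so $\sum_{h,i}\mu_{h,i}\le g$. Given a spanning tree of each $(i-1)$-tile of $h$, we obtain one for each $i$-tile by adding $\mu_{h,i}$ edges in total. Each added edge has length at most $\sqrt D\,2^i/q$.

Now take a shift $b\in\{0,\dots,R-1\}^D$. The *rank* $r(h)$ of $h=\{z_a=t\}$ is the largest $r$ such that $2^r$ divides $t+b_a$. Since $1\le t+b_a<2R$, the rank is at most $\log_2R$. Span every $r(h)$-tile of every $h$ by a tree as above. The total length of these trees is at most

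$$\Lambda(b)=\frac{\sqrt D}{q}\sum_h\sum_{i=0}^{r(h)}2^i\mu_{h,i}.$$

For a uniformly random $b$, the event $r(h)\ge i$ has probability $2^{-i}$. So the mean of $\Lambda$ is at most $\sqrt D\,g/q\le2D^{3/2}W/q$.

We choose $b$ to minimize $\Lambda$. All tiles, and all numbers $\mu_{h,i}$, can be found in $O(p\log p)$ time by repeatedly halving the coordinate ranges. Up to the factor $\sqrt D/q$, axis $a$ contributes

$$\sum_{i=0}^{\log_2R}2^i\sum_{t\equiv-b_a\ (\mathrm{mod}\ 2^i)}\mu_{\{z_a=t\},\,i}$$

to $\Lambda$, which depends only on $b_a$. For each $i$, the inner sums for all residues can be tabulated in $O(R)$ time. We can therefore try every value of $b_a$ in $O(R\log R)$ time.

We also connect by a path each set of units that share the value $\lfloor x\rfloor$. Since $p\le2m$, these paths have total length at most $\sqrt D\,p\le2\sqrt D\,W/q$. Let $T$ be the union of the paths and the tile trees. Then

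$$\ell(T)\le 4D^{3/2}W/q\le\tfrac{\eta}{2}\,\mathrm{MST}(P'). \tag{4}$$

**Step 3: contracting.** For $0\le i\le\log_2R+1$, an *$i$-cell* consists of the unit cubes whose labels $\lambda$ share the value $\lfloor(\lambda+b)/2^i\rfloor$. A piece belongs to the cells that contain its label. These cells form a quadtree, and a single cell at the top level contains all pieces.

The two pieces at a gate of $h=\{z_a=t\}$ have labels that differ only in coordinate $a$, where they equal $t-1$ and $t$. Hence they belong to different $i$-cells exactly when $i\le r(h)$.

Form a multigraph $\widehat H$ from the subdivided spanner by making two kinds of identification. Every piece keeps its length.

- Identify the units that share the value $\lfloor x\rfloor$. Mark the resulting vertex if their number is odd.
- Identify gates of the same hyperplane $h$ if they lie in the same $r(h)$-tile and their pieces belong to the same two $r(h)$-cells.

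A *boundary vertex* of a cell $Q$ is a vertex of $\widehat H$ incident both to a piece in $Q$ and to a piece outside $Q$. We claim that every cell has at most

$$w=2D(q+1)^{D-1}$$

boundary vertices.

Let $Q$ be an $i$-cell. A vertex formed from units has all its pieces in one 0-cell, so it is not a boundary vertex. A vertex formed from gates of $h$, with $r=r(h)$, has all its pieces in one $(r+1)$-cell. It can therefore be a boundary vertex only if $i\le r$.

Suppose that $i\le r$ and that this vertex meets a piece in $Q$. The other piece at the same gate lies outside $Q$, so $h$ is one of the $2D$ hyperplanes bounding $Q$. Given $h$, the two $r$-cells are determined: one contains $Q$, and the other is its neighbor across $h$. Their common face has side $2^r$, so it meets at most $(q+1)^{D-1}$ of the $r$-tiles of $h$. This proves the claim.

For a 0-cell the condition $i\le r$ always holds. The same count then shows that its pieces meet at most $w+1$ vertices in all.

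**Step 4: solving exactly.** For each cell $Q$ that contains a piece, and each set $X$ of its boundary vertices, we compute the least length of a set of pieces of $Q$ such that:

- among the boundary vertices, exactly those in $X$ have odd degree;
- every other vertex incident to a piece of $Q$ has odd degree if and only if it is marked.

For a 0-cell, process its pieces one at a time. Keep the least length for each parity pattern on its at most $w+1$ vertices, and discard the patterns that violate the second condition at the end.

For a larger cell, try all combinations of entries from its at most $2^D$ children. Add the lengths, add the parities modulo 2, and check each vertex that has ceased to be a boundary vertex. Such vertices are recognized by carrying, for each boundary vertex, a count of its incidences inside the cell and comparing it with its degree.

The work is constant per piece and per cell. There are $O(p)$ pieces and $O(\log p)$ levels. The occupied cells can thus be built from the top down, and their tables filled, in $O(p\log p)$ time. The top cell has no boundary vertices, so tracing back from its single entry gives a shortest join $\widehat J$ of $\widehat H$.

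**Step 5: walking.** Every join of $H$ becomes a join of $\widehat H$ of the same length. So $\ell(\widehat J)$ is at most the right side of (3).

Regard $\widehat J$ as a set of pieces in the uncontracted graph, and add $T$. Any two vertices that were identified are connected in $T$. Each component of $\widehat J\cup T$ therefore corresponds to a union of components of $\widehat J$ in $\widehat H$. Such a union has an even number of odd-degree vertices, hence an even number of marked vertices, and hence an even number of units.

Thus $\widehat J\cup T$ is an even network of size $O(p)$. By (3), (4) and Proposition 2, walking it gives a perfect matching of length at most $\mathrm{OPT}(P')+\eta\,\mathrm{MST}(P')$. ∎
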